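\documentclass[a4paper]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\ZFC}{\mathrm{ZFC}}
\newcommand{\ZF}{\mathrm{ZF}}
\newcommand{\AD}{\mathrm{AD}}
\newcommand{\HOD}{\mathrm{HOD}}
\newcommand{\OD}{\mathrm{OD}}
\newcommand{\Col}{\operatorname{Col}}
\newcommand{\Ult}{\operatorname{Ult}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\ran}{\operatorname{ran}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\Pot}{\mathcal{P}}

\begin{document}
\title[Determinacy of universally Baire sets]{Determinacy of universally Baire sets from strong compactness}
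\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
By a theorem of Neeman, all universally Baire sets of reals are determined if there is a Woodin cardinal. A strongly compact cardinal need not come with a Woodin cardinal, and its strong determinacy consequences have so far been obtained through core model theory. We introduce a method for converting strategies in auxiliary games that rests on the contraction mapping principle, and we use it to show that all universally Baire sets are determined if there is a strongly compact cardinal. The argument needs neither iteration trees nor fine structure, and it yields a direct proof of projective determinacy from one strongly compact cardinal. It also shows in $\ZF$ that, if all sets of reals are universally Baire, then the Axiom of Determinacy is equivalent to the coding property for sets of ordinals that Moschovakis derived from it.
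\end{abstract}
\maketitle

\section{Introduction}

Much of the interaction between large cardinals and determinacy passes through the universally Baire sets of Feng, Magidor and Woodin \cite{FMW92}. Building on the work of Martin and Steel \cite{MS89}, Neeman proved that every universally Baire set is determined if there is a Woodin cardinal, see \cite{Ne95} and \cite[Section 6]{Ne10}. Larson, Sargsyan and Wilson \cite{LSW} obtained a model of the Axiom of Determinacy ($\AD$) in which all sets of reals are universally Baire from a cardinal that is a limit of Woodin cardinals and of strong cardinals. M\"uller \cite{Mu} showed that their hypothesis is optimal. This leaves the question of what must be added to universal Baireness to obtain determinacy when there is no Woodin cardinal in the universe.

The natural test case is strong compactness. By Magidor \cite{Mag76}, the least strongly compact cardinal can be the least measurable cardinal, so there are models with a strongly compact cardinal and no Woodin cardinal. Determinacy in such models has been proved by constructing mice. A strongly compact cardinal implies $\AD^{L(\bR)}$, see Steel \cite{St05}, and the core model induction has since been taken much further, see for example \cite{SaTr}. That method reaches only those sets of reals for which a fine structural analysis is available. The same limitation appears in the work of Ikegami and Trang \cite{IT}, who assume Hod Pair Capturing in order to derive the determinacy of Suslin co-Suslin sets from the supercompactness of $\omega_1$. Our main result has no smallness assumption and no bound on the complexity of the payoff set.

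\begin{theorem}\label{thm:main}
Assume $\ZFC$.
\begin{enumerate}
\item If there is a strongly compact cardinal, or just an $\omega_1$-strongly compact cardinal, then every universally Baire set of reals is determined.
\item If $\kappa$ is $2^\kappa$-strongly compact, then every ${<}\kappa$-universally Baire set of reals is determined.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:PD}
Let $\kappa$ be strongly compact and let $G$ be $\Col(\omega,{<}\kappa)$-generic over $V$. Then all Suslin sets of the Solovay model $V(\bR^{V[G]})$ are determined. Moreover, projective determinacy holds in $V$.
\end{corollary}

The last statement is known from core model theory. To our knowledge, it had no direct proof, even for $\Pi^1_2$ sets.

The method also applies to the choiceless universes of \cite{LSW,Mu}. For a set of ordinals $B$, let $\theta_B$ be the least nonzero ordinal onto which $\bR$ cannot be mapped by an $\OD_B$ function.

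\begin{theorem}\label{thm:ZF}
Assume $\ZF$ and that all sets of reals are universally Baire. Then the following are equivalent.
\begin{enumerate}
\item $\AD$.
\item (Coding) For every ordinal $\lambda$, every surjection $\pi\colon\bR\to\lambda$ and every $Z\subseteq\lambda$, the set $\pi^{-1}[Z]$ is projective in the prewellordering induced by $\pi$.
\item For every set of ordinals $B$, $\theta_B$ is a strong limit cardinal in $\HOD_B$.
\end{enumerate}
\end{theorem}

The implication from (1) to (2) is an instance of Moschovakis' Coding Lemma \cite[Section 7D]{Mo09}, and the implication from (2) to (3) is routine. The new part is that (3) implies (1). The closest earlier results derive the determinacy of Suslin sets from partition properties \cite{KKMW} or from Turing determinacy \cite{Wo21}. We do not know whether (2) already follows from the universal Baireness of all sets of reals. We also do not know whether Hod Pair Capturing can be removed from the theorem of \cite{IT} in general.

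Together with \cite{LSW} and \cite{Mu}, Theorem \ref{thm:ZF} gives a form of M\"uller's equiconsistency in which no game is mentioned.

\begin{corollary}
The theories $T_1$ and $T_2$ below have the same consistency strength.
\begin{description}
\item[$T_1$] $\ZF$ $+$ Coding $+$ every set of reals is universally Baire.
\item[$T_2$] $\ZFC$ $+$ some cardinal is a limit both of Woodin cardinals and of strong cardinals.
\end{description}
\end{corollary}

Theorems \ref{thm:main} and \ref{thm:ZF} have a common source. In Definition \ref{def:absorbing} we isolate a reflection property for colorings of pairs, and we call the cardinals that have it \emph{absorbing}.

\begin{theorem}\label{thm:absorbing}
Assume $\ZFC$. Let $\theta$ be absorbing and let $(T,S)$ be an $H_\theta$-absolutely complementing pair of trees. Then $p[T]$ is determined.
\end{theorem}

Woodin cardinals are absorbing, so this also gives a proof of Neeman's theorem without iteration trees.

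As in Martin's proof of analytic determinacy \cite{Ma70}, we pass to an open auxiliary game, and the difficulty is to convert a winning strategy of the open player into a strategy in the original game. Our auxiliary game is modeled on Neeman's \cite{Ne95,Ne10}, as is the treatment of the closed player by a generic run. Its moves take the place of the types of \cite{MS89}. What is new is the conversion. We use two families of Lipschitz functionals, each of which takes reflected copies of the other as arguments and returns strategies. One family is defined by recursion along the given winning strategy. The other would have to be defined by recursion along the ill-founded tree $T$, and we obtain it instead as the fixed point of a contraction.

\section{Preliminaries and notation}

We write $\bR$ for ${}^\omega\omega$. All trees are nonempty trees on $\omega\times\lambda$ for some ordinal $\lambda$. For a node $t\in T$ we let $s_t\in\omega^{<\omega}$ be its first coordinate. The immediate successors of $t$ are called its \emph{children}, and the root is denoted by $\emptyset$. For $x\in\bR$ let $T_x=\{t\in T\mid s_t\subseteq x\}$. So $x\in p[T]$ iff $T_x$ has an infinite branch.

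\begin{definition}[\cite{FMW92}]
A pair of trees $(T,S)$ is \emph{$Z$-absolutely complementing} iff $\Col(\omega,Z)$ forces $p[S]=\bR\setminus p[T]$. A set $A\subseteq\bR$ is \emph{universally Baire} iff for each set $Z$ there is such a pair with $A=p[T]$. In $\ZFC$, the pair is \emph{${<}\kappa$-absolutely complementing} iff it is $\alpha$-absolutely complementing for all infinite $\alpha<\kappa$. In this case $p[T]$ is called \emph{${<}\kappa$-universally Baire}.
\end{definition}

We number the players of an integer game $0$ and $1$. Player $i$ chooses $x(n)$ for $n\equiv i \pmod 2$, and player $0$ wins the game with payoff set $A$ iff $x\in A$. Let $\cS$ be the set of all functions $\tau\colon\omega^{<\omega}\to\omega$, and put
\[ [\tau]_i=\{x\in\bR\mid x(n)=\tau(x\upharpoonright n)\text{ for all }n\equiv i\ (\mathrm{mod}\ 2)\}. \]
For $\tau\neq\tau'$ let $d(\tau,\tau')=2^{-n}$, where $n$ is the least length of a sequence on which $\tau$ and $\tau'$ differ. This makes $\cS$ a complete ultrametric space. We identify the set $\cS$ with $\bR$ through a fixed enumeration of $\omega^{<\omega}$. If $p\subseteq x$ is a finite initial segment, then $x/p$ is the real with $x=p^\frown(x/p)$.

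The absoluteness of well-foundedness gives the following fact.

\begin{fact}\label{fact:abs}
The statements ``$x\in p[T]$'', ``$p[T]\cap p[S]=\emptyset$'' and ``$[\tau]_i\cap p[S]=\emptyset$'' are absolute between transitive models of $\ZF$ containing their parameters.
\end{fact}

Let $\Pot_\kappa(X)$ be the set of subsets of $X$ of size less than $\kappa$. An ultrafilter on it is \emph{fine} iff it contains $\{Y\mid z\in Y\}$ for each $z\in X$. A regular uncountable $\kappa$ is \emph{$\lambda$-strongly compact} iff there is a $\kappa$-complete fine ultrafilter on $\Pot_\kappa(\lambda)$. An uncountable $\kappa$ is \emph{$\omega_1$-strongly compact} in the sense of Bagaria and Magidor \cite{BM14} iff for every $\lambda\geq\kappa$ there is a countably complete fine ultrafilter on $\Pot_\kappa(\lambda)$. We will use that every function into $\bR$ is constant almost everywhere with respect to a countably complete ultrafilter.

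We work in $\ZFC$, except in Subsection \ref{subsec:HOD} and in the proof of Theorem \ref{thm:ZF}.

\section{Getting an absorbing cardinal}

\subsection{Absorption}

A \emph{coloring} of a set $X$ is a function $c\colon X\times X\to\Pot(\bR)$.

\begin{definition}\label{def:absorbs}
Let $c$ be a coloring of $X$ and let $u,Z\subseteq X$. We say \emph{$u$ absorbs $Z$} iff there is a map $f\mapsto f^*$ from ${}^u\bR$ to ${}^Z\bR$ such that for all $f_0,f_1\colon u\to\bR$ and all $z_0,z_1\in Z$ there are $y_0,y_1\in u$ with
\[ c(y_0,y_1)=c(z_0,z_1),\qquad f_0(y_0)=f_0^*(z_0),\qquad f_1(y_1)=f_1^*(z_1). \]
\end{definition}

One should think of $f^*(z)$ as the value of $f$ at a typical copy of $z$ inside $u$.

\begin{definition}\label{def:absorbing}
Let $\theta$ be a regular uncountable cardinal.
\begin{enumerate}
\item Given a coloring of $X$, we say $u\subseteq X$ is \emph{$\theta$-rich in $X$} iff $|u|<\theta$ and $u$ absorbs every $Z\subseteq X$ such that $|Z|\leq 2^\gamma$ for some cardinal $\gamma<\theta$.
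\item We say $\theta$ is \emph{absorbing} iff for every $X\subseteq H_\theta$ and every coloring of $X$, some subset of $X$ is $\theta$-rich in $X$.
\end{enumerate}
\end{definition}

\subsection{Absorption from large cardinals}

Given a coloring $c$ of $X$, we say $u\subseteq X$ is \emph{$\kappa$-universal in $X$} iff for every $Y\in\Pot_\kappa(X)$ there is a map $g\colon Y\to u$ that preserves $c$, that is, $c(g(y),g(y'))=c(y,y')$ for all $y,y'\in Y$.

\begin{lemma}\label{lem:compact}
Let $\kappa$ be an uncountable cardinal, let $\delta=(2^{2^{\aleph_0}})^{<\kappa}$, and let $c$ be a coloring of some $X\subseteq H_{\delta^+}$.
\begin{enumerate}
\item There is a $\kappa$-universal subset of $X$ of size at most $\delta$.
\item If there is a countably complete fine ultrafilter on $\Pot_\kappa(2^\delta)$, then every $\kappa$-universal subset of $X$ absorbs every subset of $X$.
\end{enumerate}
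In particular, $\delta^+$ is absorbing under the hypothesis of (2).
\end{lemma}

\begin{proof}
There are at most $\delta$ colorings of ordinals $\alpha<\kappa$. For each of them that is isomorphic to the restriction of $c$ to a subset of $X$, pick one such subset. The union of these subsets is as required in (1).

For (2), note that $|H_{\delta^+}|=2^\delta$, and let $U$ be a countably complete fine ultrafilter on $\Pot_\kappa(H_{\delta^+})$. Let $u$ be $\kappa$-universal in $X$. For each $Y\in\Pot_\kappa(H_{\delta^+})$ pick a map $g_Y\colon Y\cap X\to u$ that preserves $c$. For $f\colon u\to\bR$ and $z\in X$, let $f^*(z)$ be the value of $f(g_Y(z))$ for $U$-almost all $Y$. Given $f_0,f_1,z_0,z_1$, the points $y_0=g_Y(z_0)$ and $y_1=g_Y(z_1)$ satisfy Definition \ref{def:absorbs} for $U$-almost all $Y$.
\end{proof}

If $\kappa$ is inaccessible, then $\delta=\kappa$ in this lemma. The next lemma is needed only to recover Neeman's theorem.

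\begin{lemma}
Every Woodin cardinal $\theta$ is absorbing.
\end{lemma}

\begin{proof}
Let $c$ be a coloring of $X\subseteq V_\theta$. Let $\kappa<\theta$ be ${<}\theta$-strong with respect to $X$ and $c$, and put $u=X\cap V_\kappa$. Given $Z\subseteq X$ of size less than $\theta$, take a limit ordinal $\lambda\in(\kappa,\theta)$ with $Z\subseteq V_\lambda$. Let $j\colon V\to M$ have critical point $\kappa$ and satisfy $j(\kappa)>\lambda$, $j(X)\cap V_\lambda=X\cap V_\lambda$ and $j(c)\cap V_\lambda=c\cap V_\lambda$. Then $Z\subseteq j(u)$, and we let $f^*=j(f)\upharpoonright Z$. Since $j$ fixes all reals and all sets of reals, the required $y_0$ and $y_1$ exist by elementarity.
\end{proof}

\subsection{Absorption in $\HOD$}\label{subsec:HOD}

In this subsection we work in $\ZF$ and assume that all sets of reals are universally Baire. In particular they are Suslin. By taking leftmost branches, every relation on the reals can be uniformized, and so countable choice for sets of reals holds.

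By a \emph{club} we mean a set of the form
\[ \{\sigma\in\Pot_{\omega_1}(\bR)\mid \ran(F(q))\subseteq\sigma\text{ for all }q\in\sigma^{<\omega}\} \]
for a function $F\colon\bR^{<\omega}\to{}^\omega\bR$. Clubs are nonempty, because the closure of $\emptyset$ under $F$ has a canonical enumeration. The intersection of two clubs is a club, and so is $\{\sigma\mid y\in\sigma\}$ for each real $y$. The next lemma is a standard application of absolutely complementing trees.

\begin{lemma}\label{lem:club}
Every function $h\colon\Pot_{\omega_1}(\bR)\to\bR$ is constant on a club.
\end{lemma}

\begin{proof}
View each real $y$ as coding a sequence $((y)_k\mid k<\omega)$ of reals, and let $\sigma_y$ be the range of this sequence. Let $(T,S)$ be $\bR$-absolutely complementing with
\[ p[T]=\{\langle n,m\rangle^\frown y\mid h(\sigma_y)(n)=m\}. \]
The conditions of $\Col(\omega,\bR)$ are the finite sequences of reals. Let $\dot y$ name the real coding the generic enumeration. For $n,m<\omega$ choose a condition $q_{n,m}$ and a tree $R_{n,m}\in\{T,S\}$ such that $q_{n,m}$ forces $\langle n,m\rangle^\frown\dot y\in p[R_{n,m}]$. Let $D_{n,m,k}$ be the set of extensions of $q_{n,m}$ that decide the $k$-th node of the leftmost branch witnessing this. It is dense below $q_{n,m}$. By uniformization there is a club of $\sigma$ such that, for all $n,m,k$, we have $q_{n,m}\in\sigma^{<\omega}$ and $D_{n,m,k}\cap\sigma^{<\omega}$ is dense below $q_{n,m}$ in $\sigma^{<\omega}$.

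Fix such a $\sigma$ and $n,m<\omega$. There is a surjection $e\colon\omega\to\sigma$ that has an initial segment in $D_{n,m,k}$ for every $k$. Let $y$ code $e$. The nodes decided along $e$ form a branch witnessing $\langle n,m\rangle^\frown y\in p[R_{n,m}]$. As $\sigma_y=\sigma$, it follows that $h(\sigma)(n)=m$ iff $R_{n,m}=T$. The latter does not depend on $\sigma$.
\end{proof}

The next proof reflects to least ordinal definable witnesses. This idea is borrowed from Woodin's proof that, under determinacy, $\Theta^{L(\bR)}$ is Woodin in $\HOD^{L(\bR)}$, see \cite{KoW10}. Unlike that proof, ours plays no games.

\begin{lemma}\label{lem:HOD}
Let $B$ be a set of ordinals such that $\theta_B$ is a strong limit cardinal in $\HOD_B$. Then $\theta_B$ is inaccessible and absorbing in $\HOD_B$.
\end{lemma}

\begin{proof}
Write $H=\HOD_B$ and $\theta=\theta_B$. Below, ``least'' refers to the canonical well-order of $\OD_B$. A nonempty set in $H$ has size less than $\theta$ in $H$ iff it is the range of an $\OD_B$ function on $\bR$.

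We first check that $\theta$ is regular in $H$. Suppose $h\in H$ maps some $\lambda<\theta$ cofinally into $\theta$. Let $\pi\colon\bR\to\lambda$ be an $\OD_B$ surjection, and for $\xi<\lambda$ let $\pi_\xi$ be the least $\OD_B$ surjection from $\bR$ onto $h(\xi)+1$. Then $(y,z)\mapsto\pi_{\pi(y)}(z)$ is an $\OD_B$ surjection onto $\theta$, a contradiction. So $\theta$ is inaccessible in $H$.

Let $C$ be the power set of the reals as computed in $H$. Let $X\in H$ be nonempty and let $c\colon X\times X\to C$ be in $H$. A \emph{pattern} is a function $q\colon\sigma\times\sigma\to C$ in $V$, where $\sigma\in\Pot_{\omega_1}(\bR)$. Since $|C|^H<\theta$, there is an $\OD_B$ surjection from $\bR$ onto $C$. By countable choice for sets of reals, it induces an $\OD_B$ surjection from $\bR$ onto the set of patterns.

We say $\rho\colon\bR\to X$ \emph{realizes} $q$ iff $c(\rho(y),\rho(y'))=q(y,y')$ for all $y,y'\in\sigma$. If some $\OD_B$ function realizes $q$, let $\rho_q$ be the least one. Let $u$ be the union of the ranges of all $\rho_q$. Then $u$ is an $\OD_B$ subset of $X$, so $u\in H$. Moreover $u$ is the range of the $\OD_B$ partial function $(q,y)\mapsto\rho_q(y)$, so $|u|^H<\theta$.

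Let $Z\subseteq X$ be a nonempty set in $H$ with $|Z|^H<\theta$. We show that $u$ absorbs $Z$ in $H$. Fix an $\OD_B$ surjection $\pi\colon\bR\to Z$. For $\sigma\in\Pot_{\omega_1}(\bR)$, let $q_\sigma$ be the pattern on $\sigma$ realized by $\pi$. Then $\rho_{q_\sigma}$ exists. For $z\in\pi[\sigma]$ let $g_\sigma(z)$ be the least element of
\[ \{\rho_{q_\sigma}(y)\mid y\in\sigma\text{ and }\pi(y)=z\}. \]
The map $g_\sigma\colon\pi[\sigma]\to u$ preserves $c$.

Let $f\colon u\to\bR$ be in $H$ and let $z\in Z$. The function $\sigma\mapsto f(g_\sigma(z))$ is defined on a club, so by Lemma \ref{lem:club} it is constant on a club. Let $f^*(z)$ be this constant value. It is a value of $f$ and hence lies in $H$. The map $f\mapsto f^*$ is $\OD_B$, so it belongs to $H$. Given $f_0,f_1,z_0,z_1$, take $\sigma$ in the intersection of the two relevant clubs. Then $y_0=g_\sigma(z_0)$ and $y_1=g_\sigma(z_1)$ satisfy Definition \ref{def:absorbs}.
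\end{proof}

\section{The auxiliary game}\label{sec:game}

We return to $\ZFC$. Fix a regular uncountable cardinal $\theta$, a tree $T$ and $i\in\{0,1\}$, and write $[\tau]$ for $[\tau]_i$. We assume that for every $m<\omega$ there is a node $t\in T$ with $s_t=\langle m\rangle$. Adding such nodes does not change $p[T]$ in any model, so we tacitly make this assumption about all trees below.

The players of the auxiliary game are called Challenger and Prover. Challenger has the role of player $i$ and wants the real $x$ that is played to be in $p[T]$. Prover tries to show that $T_x$ is well-founded.

\subsection{Functionals}

\begin{definition}\label{def:functional}
We define two kinds of \emph{functionals} by simultaneous recursion on rank.
\begin{enumerate}
\item A \emph{P-functional} is a function $a\colon w\to\cS$, where $w$ is a set of C-functionals, such that
\[ d(a(b),a(b'))\leq d(b,b')\quad\text{for all similar }b,b'\in w. \]
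\item A \emph{C-functional} $b$ consists of a \emph{label} $p_b\in\omega^{<\omega}$ of even length and a function from a set $u$ of P-functionals to $\cS$, also denoted by $b$, such that
\[ d(b(a),b(a'))\leq\tfrac12\, d(a,a')\quad\text{for all similar }a,a'\in u. \]
\end{enumerate}
Here two functionals $e,e'$ of the same kind are \emph{similar} iff they have the same domain and, in the case of C-functionals, the same label. For similar $e,e'$ we put
\[ d(e,e')=\sup\{d(e(y),e'(y))\mid y\in\dom(e)\}, \]
where $\sup\emptyset=0$.
\end{definition}

Domains may be empty, and constant functions satisfy both inequalities. Each similarity class is a complete metric space, since the inequalities are preserved under uniform limits. If the common domain of a similarity class is in $H_\theta$, then the class is a subset of $H_\theta$ and has size at most $2^\gamma$ for some $\gamma<\theta$.

\begin{definition}\label{def:good}
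Let $x\in\bR$. We define by recursion on rank when a functional is \emph{$x$-good}.
\begin{enumerate}
\item A P-functional $a$ is $x$-good iff $x/p_b\notin[a(b)]$ for every $x$-good $b\in\dom(a)$.
\item A C-functional $b$ is $x$-good iff $p_b\subseteq x$ and $x/p_b\notin[b(a)]$ for every $x$-good $a\in\dom(b)$.
\end{enumerate}
Let $\Gamma(e)=\{x\in\bR\mid e\text{ is $x$-good}\}$.
\end{definition}

So an $x$-good functional, given an $x$-good argument, returns a strategy that eventually deviates from $x$.

From now on every set of functionals of one kind carries the following coloring. The color $c(e,e')$ is a set of reals that codes, in some fixed simple way,
\begin{itemize}
\item the sets $\Gamma(e)$ and $\Gamma(e')$,
\item the labels of $e$ and $e'$, if they are C-functionals, and
\item whether $e$ and $e'$ are similar and, if so, the number $d(e,e')$.
\end{itemize}
Absorption will be used only through the next lemma.

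\begin{lemma}\label{lem:extension}
Let $Z$ be a similarity class and let $u$ be a set of functionals of the same kind that absorbs $Z$ via the map $f\mapsto f^*$. Let $e,e'$ be similar functionals of the other kind with domain $u$. Put $L=1$ if they are P-functionals and $L=\frac12$ if they are C-functionals.
\begin{enumerate}
\item For every $z\in Z$ there is some $y\in u$ such that $e(y)=e^*(z)$, $\Gamma(y)=\Gamma(z)$, and $y$ has the same label as $z$ if $z$ has a label.
\item For all $z,z'\in Z$,
\[ d\big(e^*(z),(e')^*(z')\big)\leq\max\{d(e,e'),\,L\cdot d(z,z')\}. \]
\end{enumerate}
\end{lemma}

\begin{proof}
Given $z,z'\in Z$, take $y,y'\in u$ with $c(y,y')=c(z,z')$, $e(y)=e^*(z)$ and $e'(y')=(e')^*(z')$. Then $y$ is as in (1). Moreover $y$ and $y'$ are similar and $d(y,y')=d(z,z')$. Hence
\begin{align*}
d(e(y),e'(y'))&\leq\max\{d(e(y),e'(y)),\,d(e'(y),e'(y'))\}\\
&\leq\max\{d(e,e'),\,L\cdot d(z,z')\}.\qedhere
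\end{align*}
\end{proof}

\subsection{Systems}

\begin{definition}\label{def:system}
A \emph{system for $(T,i)$} consists of an ordinal $\eta$ and sets $u(t,\beta),w(t,\beta)\in H_\theta$, for $t\in T$ and $\beta\leq\eta$, with the following properties.
\begin{enumerate}
\item $u(t,\beta)\subseteq X(t,\beta)$, where $X(t,\beta)$ is the set of all P-functionals $a$ such that $\dom(a)=w(t,\beta')$ for some $\beta'<\beta$.
\item $w(t,\beta)\subseteq Y(t,\beta)$, where $Y(t,\beta)$ is the set of all C-functionals $b$ such that $s_{t'}\subseteq p_b$ and $\dom(b)=u(t',\beta)$ for some child $t'$ of $t$.
\item There is some $\beta<\eta$ such that $w(t,\eta)=w(t,\beta)$ for all $t\in T$.
\end{enumerate}
The system is \emph{rich} iff each $u(t,\beta)$ is $\theta$-rich in $X(t,\beta)$ and each $w(t,\beta)$ is $\theta$-rich in $Y(t,\beta)$.
\end{definition}

Clause (3) is our substitute for the local indiscernibles of \cite{MS89,Ne10}.

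\begin{lemma}\label{lem:system}
Suppose $F$ assigns to each set $X\subseteq H_\theta$ of functionals of one kind a subset $F(X)\subseteq X$ of size less than $\theta$. Then there is a system for $(T,i)$ with $u(t,\beta)=F(X(t,\beta))$ and $w(t,\beta)=F(Y(t,\beta))$ for all $t$ and $\beta$. In particular, there is a rich system if $\theta$ is absorbing.
\end{lemma}

\begin{proof}
The two equations define $u(t,\beta)$ and $w(t,\beta)$ for all ordinals $\beta$ by recursion. At stage $\beta$ we first define $u(t,\beta)$ for all $t$ and then $w(t,\beta)$ for all $t$. As $\theta$ is regular, all these sets are in $H_\theta$. The map $\beta\mapsto(w(t,\beta)\mid t\in T)$ sends the ordinals into a set, so it takes the same value at two ordinals $\beta<\eta$.
\end{proof}

\subsection{The rules of the game}

\begin{definition}\label{def:game}
Fix a system for $(T,i)$ and put $w_0=w(\emptyset,\eta)$. The game $\cG(T,i)$ has $\omega$ rounds. Round $n$ is played as follows.
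\begin{enumerate}
\item The integers $x(2n)$ and $x(2n+1)$ are played in this order. Challenger plays $x(2n+i)$ and Prover plays the other one.
\item Challenger plays a \emph{challenge} $(l,u)$, where $l\leq n$ and $u\in H_\theta$. It is legal iff there are $t\in T$, a child $t'$ of $t$ and $\beta\leq\eta$ such that
\[ w_l=w(t,\beta),\qquad s_{t'}\subseteq x\upharpoonright(2n+2),\qquad u=u(t',\beta). \]
\item Prover plays a set $w_{n+1}$ that is the domain of some member of $u$. If $u$ is empty, the game ends and she loses.
\end{enumerate}
Prover wins all infinite runs.
\end{definition}

By our assumption on $T$, Challenger always has a legal challenge with $l=0$. A challenge that is legal in some round stays legal in all later rounds. The objects $t,t',\beta$ are not part of the challenge, so all moves are in $H_\theta$, however large $T$ is. The game is open for Challenger and hence determined.

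\section{Proving determinacy}

\subsection{Prover cannot win on both sides}

The following lemma does not use richness.

\begin{lemma}\label{lem:prover}
Let $(T,S)$ be $H_\theta$-absolutely complementing, and fix systems for $(T,0)$ and for $(S,1)$. Then Challenger has a winning strategy in $\cG(T,0)$ or in $\cG(S,1)$.
\end{lemma}

\begin{proof}
Otherwise Prover has winning strategies in both games. Work in a $\Col(\omega,H_\theta)$-generic extension, and let $(e_n\mid n<\omega)$ list each element of $\omega\times H_\theta^V$ infinitely often. We build infinite runs of both games according to Prover's strategies, with a common real $x$. Her strategy in $\cG(S,1)$ provides $x(2n)$, her strategy in $\cG(T,0)$ provides $x(2n+1)$, and Challenger copies each of these moves into the other game. In round $n$ of either game, Challenger plays $e_n$ if it is a legal challenge in that game, and some legal challenge otherwise. All finite positions are in $V$, so the strategies apply to them and Prover never loses. Every challenge that ever becomes legal is eventually played.

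Suppose $(t_k\mid k<\omega)$ is a branch through $T_x$, with $t_0=\emptyset$. We recursively find ordinals $\beta_k\leq\eta$ such that $w(t_k,\beta_k)$ is one of the sets $w_l$ in the run of $\cG(T,0)$. Let $\beta_0=\eta$. If $w(t_k,\beta_k)=w_l$, then the challenge $(l,u(t_{k+1},\beta_k))$ eventually becomes legal, so it is played. Prover answers with the domain of a member of $X(t_{k+1},\beta_k)$. This domain is $w(t_{k+1},\beta_{k+1})$ for some $\beta_{k+1}<\beta_k$. We have produced an infinite descending sequence of ordinals.

So $x\notin p[T]$. The same argument gives $x\notin p[S]$, contrary to the hypothesis on $(T,S)$.
\end{proof}

\subsection{A fixed point}

In this subsection and the next, fix $T$, $i$ and a rich system for $(T,i)$.

\begin{lemma}\label{lem:fixedpoint}
There is a P-functional with domain $w(\emptyset,\eta)$ that is $x$-good for every $x\notin p[T]$.
\end{lemma}

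\begin{proof}
For $t\in T$ let $Z_t$ be the set of all P-functionals with domain $w(t,\eta)$. The product $\mathcal Z=\prod_{t\in T}Z_t$, with the supremum metric, is a nonempty complete metric space. By Definition \ref{def:system}(3) we have $Z_t\subseteq X(t,\eta)$. So $u(t,\eta)$ absorbs $Z_t$, and we fix a map $f\mapsto f^{(t)}$ witnessing this.

For $t\in T$ and $b\in w(t,\eta)$, choose a child $t'=t'(t,b)$ of $t$ such that
\[ s_{t'}\subseteq p_b\quad\text{and}\quad\dom(b)=u(t',\eta). \]
We make this choice so that it depends only on $t$ and the similarity class of $b$. For $\vec a=(a_t\mid t\in T)\in\mathcal Z$, $t\in T$ and $b\in w(t,\eta)$, define
\[ \Phi(\vec a)_t(b)=b^{(t')}(a_{t'}),\qquad\text{where }t'=t'(t,b). \]
Let $\vec a,\vec a\,'\in\mathcal Z$ and let $b,b'\in w(t,\eta)$ be similar. Then $t'(t,b)=t'(t,b')$, so Lemma \ref{lem:extension}(2) gives
\[ d\big(\Phi(\vec a)_t(b),\Phi(\vec a\,')_t(b')\big)\leq\max\{d(b,b'),\tfrac12\,d(\vec a,\vec a\,')\}. \]
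Taking $\vec a=\vec a\,'$, we see that $\Phi(\vec a)_t$ is a P-functional, so $\Phi$ maps $\mathcal Z$ to itself. Taking $b=b'$, we see that $\Phi$ is a contraction. By Banach's fixed point theorem there is some $\vec a\in\mathcal Z$ with $\Phi(\vec a)=\vec a$.

Let $x\notin p[T]$. We show by induction on the well-founded tree $T_x$ that $a_t$ is $x$-good for every $t\in T_x$. Let $b\in w(t,\eta)$ be $x$-good and put $t'=t'(t,b)$. Then $s_{t'}\subseteq p_b\subseteq x$. So $t'$ is a child of $t$ in $T_x$, and $a_{t'}$ is $x$-good by the inductive hypothesis. By Lemma \ref{lem:extension}(1) there is an $x$-good $\bar a\in\dom(b)$ with
\[ b(\bar a)=b^{(t')}(a_{t'})=a_t(b). \]
Since $b$ is $x$-good, $x/p_b\notin[a_t(b)]$. This completes the induction, and $a_\emptyset$ is as desired.
\end{proof}

\subsection{Converting Challenger's strategy}

Suppose $\Sigma$ is a winning strategy for Challenger in $\cG(T,i)$. By a \emph{position} we now mean a sequence $\pi$ of finitely many completed rounds played according to $\Sigma$. A position with $n$ rounds determines a sequence $p_\pi\in\omega^{2n}$ of integer moves and sets $w_0,\dots,w_n$. A \emph{stack for $\pi$} is a tuple $\vec a=(a_0,\dots,a_n)$ of P-functionals with $\dom(a_l)=w_l$ for all $l\leq n$. For two stacks for $\pi$ let $d(\vec a,\vec a\,')=\max_{l\leq n}d(a_l,a_l')$.

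\begin{lemma}\label{lem:challenger}
For every position $\pi$ there is a function $E_\pi$ from the stacks for $\pi$ to $\cS$ such that
\begin{enumerate}
\item[(a)] $d(E_\pi(\vec a),E_\pi(\vec a\,'))\leq\frac12\,d(\vec a,\vec a\,')$, and
\item[(b)] if $p_\pi\subseteq x$ and all entries of $\vec a$ are $x$-good, then $x/p_\pi\notin[E_\pi(\vec a)]$.
\end{enumerate}
\end{lemma}

\begin{proof}
As $\Sigma$ is winning, the tree of positions is well-founded. We define $E_\pi$ by recursion, assuming that functions with (a) and (b) have been fixed for all proper extensions of $\pi$.

Call $r\in\omega^2$ \emph{allowed} iff it is consistent with $\Sigma$ that $r$ is the pair of integers played in the round following $\pi$. Fix an allowed $r$ and put $p=p_\pi{}^\frown r$. Let $(l,u)$ be the challenge that $\Sigma$ plays next, and fix $t,t',\beta$ witnessing that it is legal. Let $Z$ be the set of all C-functionals with label $p$ and domain $u$. Then $Z\subseteq Y(t,\beta)$, so $w_l=w(t,\beta)$ absorbs $Z$. Fix a map $f\mapsto f^*$ witnessing this. These choices depend only on $\pi$ and $r$.

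For $a\in u$ let $\pi_a$ be the position obtained when Prover completes this round by playing $\dom(a)$. If $\vec a$ is a stack for $\pi$, then $\vec a^\frown a$ is a stack for $\pi_a$. Let $b_{\vec a}$ have label $p$ and values
\[ b_{\vec a}(a)=E_{\pi_a}(\vec a^\frown a)\qquad\text{for }a\in u. \]
If $a,a'\in u$ are similar, then $\pi_a=\pi_{a'}$. So by (a) for the positions $\pi_a$, $b_{\vec a}$ is a C-functional, and hence $b_{\vec a}\in Z$. By (a) again,
\[ d(b_{\vec a},b_{\vec a\,'})\leq\tfrac12\,d(\vec a,\vec a\,'). \]
The entry $a_l$ of the stack has domain $w_l$, so we can put
\[ \tau_r(\vec a)=a_l^*(b_{\vec a}). \]
Lemma \ref{lem:extension}(2) yields
\begin{equation}\label{eq:tau}
d(\tau_r(\vec a),\tau_r(\vec a\,'))\leq\max\{d(a_l,a_l'),\,d(b_{\vec a},b_{\vec a\,'})\}\leq d(\vec a,\vec a\,').
\end{equation}

Now let $E_\pi(\vec a)$ be the strategy that follows $\Sigma$ for one round and then switches to $\tau_r(\vec a)$. More precisely, its value at $q\in\omega^i$ is the integer that $\Sigma$ plays after $\pi^\frown q$. Its value at $r^\frown q$ is $\tau_r(\vec a)(q)$ whenever $r$ is allowed. All its other values are $0$. The values on sequences of length less than $2$ do not depend on $\vec a$, so \eqref{eq:tau} implies (a).

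For (b), suppose that $p_\pi\subseteq x$, that all entries of $\vec a$ are $x$-good, and that $x/p_\pi\in[E_\pi(\vec a)]$. Then $r=(x/p_\pi)\upharpoonright2$ is allowed and, in the notation above for this $r$,
\[ x/p\in[\tau_r(\vec a)]. \]
By (b) for the positions $\pi_a$, the functional $b_{\vec a}$ is $x$-good. By Lemma \ref{lem:extension}(1) there is an $x$-good $\bar b\in w_l$ with label $p$ such that $a_l(\bar b)=\tau_r(\vec a)$. Since $a_l$ is $x$-good, $x/p\notin[\tau_r(\vec a)]$. This is a contradiction.
\end{proof}

\begin{lemma}\label{lem:conversion}
If Challenger has a winning strategy in the game $\cG(T,i)$ given by a rich system, then there is some $\tau\in\cS$ with $[\tau]_i\subseteq p[T]$.
\end{lemma}

\begin{proof}
Let $a$ be the functional from Lemma \ref{lem:fixedpoint}. Then $(a)$ is a stack for the empty position. Put $\tau=E_\emptyset((a))$. If $x\notin p[T]$, then $a$ is $x$-good, so $x\notin[\tau]_i$ by Lemma \ref{lem:challenger}(b).
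\end{proof}

\subsection{The main theorems}

\begin{proof}[Proof of Theorem \ref{thm:absorbing}]
By Lemma \ref{lem:system} there are rich systems for $(T,0)$ and $(S,1)$. By Lemmas \ref{lem:prover} and \ref{lem:conversion} there is some $\tau$ with $[\tau]_0\subseteq p[T]$ or $[\tau]_1\subseteq p[S]$. As $p[S]=\bR\setminus p[T]$, $\tau$ is a winning strategy for one of the players.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Part (1) follows from Lemma \ref{lem:compact} and Theorem \ref{thm:absorbing}.

For (2), let $\theta=\kappa^+$ and let $(T,S)$ be ${<}\kappa$-absolutely complementing. The cardinal $\kappa$ is measurable. Let $j\colon V\to M$ be the ultrapower embedding given by a normal measure on $\kappa$. Then $M$ is closed under $\kappa$-sequences, so $H_\theta^M=H_\theta$. Moreover, $M$ computes the functionals in $H_\theta$ and their colors correctly, and $\kappa$-universality is absolute between $M$ and $V$. As $|H_\theta|^M<j(\kappa)$, the pair $(j(T),j(S))$ is $H_\theta$-absolutely complementing in $M$.

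Apply Lemmas \ref{lem:compact}(1) and \ref{lem:system} inside $M$. This gives systems in $M$ for $(j(T),0)$ and $(j(S),1)$ in which each $u(t,\beta)$ is $\kappa$-universal in $X(t,\beta)$ and each $w(t,\beta)$ is $\kappa$-universal in $Y(t,\beta)$. They are also systems in $V$, and they are rich in $V$ by Lemma \ref{lem:compact}(2). The associated games have the same legal positions in $M$ and in $V$.

By Lemma \ref{lem:prover} applied inside $M$, Challenger has a winning strategy in $M$ for one of the two games. It remains winning in $V$ by the absoluteness of well-foundedness. By Lemma \ref{lem:conversion} applied in $V$, there is some $\tau$ with $[\tau]_0\subseteq p[j(T)]$ or $[\tau]_1\subseteq p[j(S)]$. Finally, $p[j(T)]=p[T]$ and $p[j(S)]=p[S]$, because $j$ fixes every real.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ZF}]
That (1) implies (2) is the Coding Lemma \cite[Section 7D]{Mo09}.

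Assume (2). Let $0<\lambda<\theta_B$ and let $\pi\colon\bR\to\lambda$ be an $\OD_B$ surjection. The sets that are projective in the associated prewellordering are parametrized by reals in an $\OD_B$ way. So there is an $\OD_B$ surjection from $\bR$ onto $\Pot(\lambda)$, and hence one onto $\Pot(\lambda)\cap\HOD_B$. Thus $2^{|\lambda|}<\theta_B$ in $\HOD_B$, and (3) holds.

Assume (3) and let $A\subseteq\bR$. Let $\Theta$ be the least nonzero ordinal that is not a surjective image of $\bR$. Let $(T,S)$ be $\Theta$-absolutely complementing with $p[T]=A$, and let $B$ be a set of ordinals coding $(T,S)$. By Lemma \ref{lem:HOD}, $\theta=\theta_B$ is inaccessible and absorbing in $\HOD_B$. Since $\theta\leq\Theta$, every condition in $\Col(\omega,\theta)$ belongs to a $\HOD_B$-generic filter lying in a $\Col(\omega,\Theta)$-extension of $V$. By Fact \ref{fact:abs}, $(T,S)$ is therefore $\theta$-absolutely complementing in $\HOD_B$, where $|H_\theta|=\theta$.

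Theorem \ref{thm:absorbing}, applied in $\HOD_B$, gives some $\tau$ such that $[\tau]_0\cap p[S]=\emptyset$ or $[\tau]_1\cap p[T]=\emptyset$ holds there. By Fact \ref{fact:abs} the same holds in $V$. So $A$ is determined.
\end{proof}

\subsection{Suslin sets and projective determinacy}

For Corollary \ref{cor:PD} we need a supply of absolutely complementing trees. The argument for the following lemma is due to Woodin, cf.\ \cite[Section 4]{St09}, and uses the tree of Martin and Solovay \cite{MSo69}. We include it to show that strong compactness suffices.

\begin{lemma}\label{lem:complement}
Let $\kappa$ be strongly compact and let $T$ be a tree. There is some $\alpha<\kappa$ such that every $\Col(\omega,\alpha)$-generic extension contains a tree $S$ for which $(T,S)$ is ${<}\kappa$-absolutely complementing.
\end{lemma}

\begin{proof}
Let $m$ be the set of $\kappa$-complete ultrafilters on $T$. Each $\mu\in m$ concentrates on the nodes with some fixed first coordinate $s_\mu$. We say $\mu'$ \emph{extends} $\mu$ iff $s_\mu\subsetneq s_{\mu'}$ and $\mu$ is the image of $\mu'$ under restriction of nodes to length $|s_\mu|$.

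Let $U$ be a $\kappa$-complete fine ultrafilter on $\Pot_\kappa(m\cup\kappa)$ and let $j\colon V\to M$ be its ultrapower embedding. There are $\sigma\in M$ and an infinite $\alpha<j(\kappa)$ with $j[m]\subseteq\sigma\subseteq j(m)$ and $|\sigma|^M\leq\alpha$. By elementarity it suffices to show that, in $M$, $\alpha$ is as required for $j(T)$ and $j(\kappa)$.

Let $g$ be $\Col(\omega,\alpha)$-generic over $V$, and write $\sigma=\{\nu_k\mid k<\omega\}$ in $M[g]$. If $\nu_l$ extends $\nu_k$, let $i_{k,l}\colon\Ult(M,\nu_k)\to\Ult(M,\nu_l)$ be the natural embedding. Let $S\in M[g]$ be the tree whose branches are the pairs $(x,(\beta_k\mid k<\omega))$, with all $\beta_k$ below a sufficiently large bound, such that
\[ \beta_l<i_{k,l}(\beta_k)\quad\text{whenever $\nu_l$ extends $\nu_k$ and $s_{\nu_l}\subseteq x$.} \]

Suppose $x\notin p[j(T)]$ lies in an extension of $M[g]$ by a forcing of size less than $j(\kappa)$. If $s_{\nu_k}\subseteq x$, then, as $\nu_k$ is $j(\kappa)$-complete in $M$, the rank function of $j(T)_x$ agrees with a function in $M$ on a set in $\nu_k$. Let $\beta_k$ be the ordinal that this function represents, and let $\beta_k=0$ for the remaining $k$. These ordinals witness $x\in p[S]$.

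It remains to show that $p[j(T)]\cap p[S]=\emptyset$. By Fact \ref{fact:abs} we may do so in $V[g]$. Suppose $(x,(\beta_k\mid k<\omega))$ is a branch through $S$ and $(t_n\mid n<\omega)$ is a branch through $j(T)_x$. For each $n$, the ultrafilter
\[ \mu_n=\{A\in\Pot(T)^V\mid t_n\in j(A)\} \]
belongs to $m$. Moreover $s_{\mu_n}=x\upharpoonright n$ and $\mu_{n+1}$ extends $\mu_n$. Let $j'$ be the ultrapower embedding of $M$ given by $j(U)$. By elementarity,
\[ j(\mu_n)=\{A\in\Pot(j(T))^M\mid j(t_n)\in j'(A)\}. \]
Pick $k_n$ with $j(\mu_n)=\nu_{k_n}$, and let $h_n\in M$ be an ordinal-valued function representing $\beta_{k_n}$ in $\Ult(M,\nu_{k_n})$. Then $h_{n+1}(t)<h_n(t\upharpoonright n)$ for $j(\mu_{n+1})$-almost all $t$. So the ordinals $j'(h_n)(j(t_n))$ form an infinite descending sequence, a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:PD}]
Every tree $T$ in the Solovay model belongs to $V[G\upharpoonright\alpha]$ for some $\alpha<\kappa$, and $\kappa$ is strongly compact in each of these models. By Lemma \ref{lem:complement} there are $\beta<\kappa$ and a tree $S$ such that $(T,S)$ is ${<}\kappa$-absolutely complementing in $V[G\upharpoonright\beta]$. Then $p[S]=\bR\setminus p[T]$ in $V[G]$. By Theorem \ref{thm:main}(2), one player has a winning strategy for $p[T]$ in $V[G\upharpoonright\beta]$. By Fact \ref{fact:abs} it is still winning in $V[G]$.

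So the Suslin sets of the Solovay model are determined and closed under complements. They are also closed under projections, and hence projective determinacy holds in $V[G]$.

By Moschovakis' second periodicity theorem \cite[Section 6C]{Mo09}, projective determinacy implies that every lightface projective relation is the projection of an ordinal definable tree. By the homogeneity of the collapse, these trees of $V[G]$ belong to $V$. Consequently, if $V[G]$ satisfies $\exists y\,\varphi(x,y)$ for a projective formula $\varphi$ and a real $x\in V$, then $V[G]$ satisfies $\varphi(x,y)$ for some real $y\in V$. By the Tarski--Vaught criterion, $V$ and $V[G]$ agree on all projective statements with parameters in $V$. So projective determinacy holds in $V$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BM14} J.~Bagaria and M.~Magidor, \emph{On $\omega_1$-strongly compact cardinals}, J. Symb. Log. 79 (2014), 266--278.

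\bibitem{FMW92} Q.~Feng, M.~Magidor and W.~H. Woodin, \emph{Universally Baire sets of reals}, in: Set Theory of the Continuum, MSRI Publications 26, Springer, 1992, 203--242.

\bibitem{IT} D.~Ikegami and N.~Trang, \emph{On supercompactness of $\omega_1$}, arXiv:1904.01815.

\bibitem{KKMW} A.~S. Kechris, E.~M. Kleinberg, Y.~N. Moschovakis and W.~H. Woodin, \emph{The axiom of determinacy, strong partition properties and nonsingular measures}, in: Cabal Seminar 77--79, Lecture Notes in Math. 839, Springer, 1981.

\bibitem{KoW10} P.~Koellner and W.~H. Woodin, \emph{Large cardinals from determinacy}, in: Handbook of Set Theory, Springer, 2010.

\bibitem{LSW} P.~B. Larson, G.~Sargsyan and T.~Wilson, \emph{A model of the Axiom of Determinacy in which every set of reals is universally Baire}, Forum Math. Sigma 13 (2025), e94.

\bibitem{Mag76} M.~Magidor, \emph{How large is the first strongly compact cardinal? or a study on identity crises}, Ann. Math. Logic 10 (1976), 33--57.

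\bibitem{Ma70} D.~A. Martin, \emph{Measurable cardinals and analytic games}, Fund. Math. 66 (1970), 287--291.

\bibitem{MSo69} D.~A. Martin and R.~M. Solovay, \emph{A basis theorem for $\Sigma^1_3$ sets of reals}, Ann. of Math. 89 (1969), 138--159.

\bibitem{MS89} D.~A. Martin and J.~R. Steel, \emph{A proof of projective determinacy}, J. Amer. Math. Soc. 2 (1989), 71--125.

\bibitem{Mo09} Y.~N. Moschovakis, \emph{Descriptive Set Theory}, second edition, Amer. Math. Soc., 2009.

\bibitem{Mu} S.~M\"uller, \emph{The consistency strength of determinacy when all sets are universally Baire}, arXiv:2106.04244.

\bibitem{Ne95} I.~Neeman, \emph{Optimal proofs of determinacy}, Bull. Symb. Log. 1 (1995), 327--339.

\bibitem{Ne10} I.~Neeman, \emph{Determinacy in $L(\mathbb R)$}, in: Handbook of Set Theory, Springer, 2010.

\bibitem{SaTr} G.~Sargsyan and N.~Trang, \emph{The Largest Suslin Axiom}, Lecture Notes in Logic, Cambridge University Press, 2024.

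\bibitem{St05} J.~R. Steel, \emph{PFA implies $\mathrm{AD}^{L(\mathbb R)}$}, J. Symb. Log. 70 (2005), 1255--1296.

\bibitem{St09} J.~R. Steel, \emph{The derived model theorem}, in: Logic Colloquium 2006, Cambridge University Press, 2009.

\bibitem{Wo21} W.~H. Woodin, \emph{Turing determinacy and Suslin sets}, New Zealand J. Math. 52 (2021--2022).

\end{thebibliography}
\end{document}
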